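# Optimal Morse shellings, h-tileable manifolds, and a non-partitionable 3-sphere

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Salepci and Welschinger [SW] introduced Morse tilings and Morse shellings. These extend classical partitions and shellings by allowing tiles other than the classical, or *basic*, ones. An *h-tiling* uses only basic tiles. (We use this term as in [SW]; later papers also allow critical tiles.) Definitions are recalled in Section 2.

**Previous results.** The main theorem of [SW] realizes the numbers of critical points of any Morse function on a closed manifold of dimension at most 3 by a Morse shelled triangulation. The strongest extension I know is due to Welschinger [W3]. Every discrete Morse function on a complex $K$ induces a Morse shelling of the second barycentric subdivision $\operatorname{Sd}^2K$ with the same critical numbers, and hence the theorem of [SW] holds in all dimensions. Neither theorem bounds the number of non-basic tiles. Shellings by basic and critical tiles exist after stellar subdivisions [W2], but without control on the critical tiles.

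Two further questions are raised in [SW].

- Which closed 3-manifolds have h-tileable triangulations? Products of a sphere and a torus have them [W1].
- Is there a closed triangulated manifold with no Morse tiling?

We strengthen the main theorem in all dimensions and answer both questions.

**New results.** The *defect* of a tile is the number of its minimal faces minus one. A classical shelling step has defect zero. Given $c=(c_0,\dots,c_n)$, say that an $n$-dimensional Morse tiling has *type $c$* if it has exactly $c_k$ critical tiles of index $k$ for each $k$, exactly
$$\sum_{k=1}^{n-1}\binom{n-1}{k}c_k\ \text{ non-basic tiles},\qquad\text{and total defect }\ \sum_{k=0}^{n-1}\binom{n}{k+1}c_k .$$

**Theorem 1.** Let $M$ be a closed smooth $n$-manifold with a smooth triangulation $K$. Let $f$ be a Morse function on $M$ with $c_k$ critical points of index $k$.

1. For all large $d$, the complex $\operatorname{Sd}^dK$ has a Morse shelling of type $c$.
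2. Every Morse shelling of every triangulation of $M$ has total defect at least $\sum_k\binom n{k+1}b_k(M;\mathbb F)$, for every field $\mathbb F$.

So the number of non-classical steps depends only on $c$; in dimension 3 it is $2c_1+c_2$. When $f$ is perfect, the total defect is the least possible. Part 1 comes from the following result, which also covers vector fields with closed paths.

**Theorem 2.** Let $K$ be a pure $n$-dimensional complex and $W$ a discrete vector field on $K$ with $c_k$ critical $k$-faces.

1. If the links of all nonempty faces are Cohen–Macaulay over a field, then $\operatorname{Sd}^2K$ has a Morse tiling of type $c$.
2. If these links are shellable and $W$ is a gradient field, then $\operatorname{Sd}^2K$ has a Morse shelling of type $c$.

The link hypothesis of part 1 holds for all triangulated manifolds. That of part 2 holds for all triangulated manifolds of dimension at most 3.

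**Theorem 3.**

1. Let $M$ be a closed connected triangulable $n$-manifold, $n\ge1$, and let $c\in\mathbb Z_{\ge0}^{n+1}$. Some triangulation of $M$ has a Morse tiling of type $c$ if and only if $\sum(-1)^kc_k=\chi(M)$.
2. Such an $M$ has an h-tileable triangulation if and only if $\chi(M)\ge0$. It has a partitionable triangulation if and only if $n$ is odd or $\chi(M)\geq1$. In particular, every closed connected 3-manifold has both.
3. The second barycentric subdivision of every Cohen–Macaulay complex is partitionable.

Stanley's conjecture that Cohen–Macaulay complexes are partitionable was disproved in [DGKM]; see [JV] for a balanced counterexample. Part 3 shows that it becomes true after two barycentric subdivisions. Some subdivision is needed even for spheres.

**Theorem 4.**

1. Every closed 3-manifold has a triangulation in which more than $1/300$ of the tiles of any Morse tiling are non-basic. In particular, there are non-partitionable simplicial 3-spheres and 3-balls.
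2. Some PL sphere of dimension $1199$ has no Morse tiling. Every closed PL manifold of dimension at least $1200$ has a PL triangulation with no Morse tiling.

Whether every simplicial ball is partitionable was asked in [DGKM]. To my knowledge, no non-partitionable ball or sphere was known.

## 2. Tiles and matchings

Complexes are finite and contain the empty face. Let $F$ be a facet of a pure $n$-dimensional complex, and let $R,Q\subseteq F$ be disjoint with $Q\ne\emptyset$. The corresponding *Morse tile* is
$$T(F;R,Q)=\{X:\ R\subseteq X\subseteq F,\ X\cap Q\neq\emptyset\}.$$
This is the tile $T^{n,l}_k$ of [SW] with $k=|R|$ and $l=n-|Q|$. Its defect is $|Q|-1$. It is *critical of index $|R|$* if $R\cup Q=F$.

An *interval* always means a set $[R,F]=\{X:R\subseteq X\subseteq F\}$ with $F$ a facet. The *basic* tiles are the intervals with $R\neq\emptyset$ and the *closed simplices* $[\emptyset,F]\setminus\{\emptyset\}$. A closed simplex is critical of index $0$, and a *singleton* $[F,F]$ is critical of index $n$. The intervals with $\emptyset\ne R\ne F$ are called *proper*. They are basic, non-critical and of defect zero.

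A *Morse tiling* is a partition of the nonempty faces into Morse tiles. A complex is *partitionable* if the set of all its faces has a partition into intervals. For $n\geq 1$, this amounts to an h-tiling with exactly one closed simplex.

An ordered partition $S_1,\dots,S_r$ of a set of faces is *monotone* if $X\subseteq Y$, $X\in S_i$, $Y\in S_j$ imply $i\le j$. A *Morse shelling* is a monotone Morse tiling. Refining each part of a monotone partition monotonically gives a monotone partition.

A *discrete vector field* is a set of disjoint pairs $(\sigma,\tau)$ of nonempty faces, with $\sigma$ of codimension one in $\tau$. Unmatched faces are *critical*. The field is a *gradient field* if the face poset has a linear extension in which matched faces are consecutive; see [K, Theorem 11.2].

The next two lemmas are standard; compare [M] and [C].

**Lemma 2.1.** Consider a finite-dimensional chain complex over a field, with bases $E_i$. There is a matching of basis elements such that $\alpha$ occurs in $\partial\beta$ for each pair $(\alpha,\beta)$, and exactly $\dim H_i$ elements of $E_i$ are unmatched.

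*Proof.* Choose $U_i\subseteq E_i$ whose boundaries form a basis of the image of $\partial_i$. No nonzero cycle is supported on $U_i$. Hence the submatrix of $\partial_{i+1}$ with columns $U_{i+1}$ and rows $E_i\setminus U_i$ has independent columns. A nonzero term of a nonzero maximal minor matches $U_{i+1}$ into $E_i\setminus U_i$. This leaves $|E_i|-|U_i|-|U_{i+1}|=\dim H_i$ elements unmatched. ∎

**Lemma 2.2.** Let $w$ be a vertex of a Cohen–Macaulay complex $P$. Then $P$ has a vector field in which $w$ is critical and all other critical faces are facets. If $P$ is shellable, it has such a gradient field.

*Proof.* For the first claim, apply Lemma 2.1 to the chain complex of the pair $(P,w)$.

For the second, we may assume $\dim P\ge1$. In each non-singleton interval $[R,F]$ of a shelling, match faces by adding or removing a fixed vertex of $F\setminus R$. Discard the pair containing $\emptyset$. This gives a gradient field whose critical faces are one vertex and some facets. Its vertex–edge pairs form a spanning tree directed towards that vertex. Redirect the tree towards $w$; this creates no closed path. ∎

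## 3. Partitioning a subdivided join

In Sections 3 and 4 we treat two cases together. In the *ordered case*, the given partitions are monotone and the constructed ones must be monotone too. In the *plain case*, orders are ignored.

Let $\Lambda$ be a pure complex with vertex set $V(\Lambda)$. A face of $\operatorname{Sd}\Lambda$ is a chain of nonempty faces of $\Lambda$. We represent it by any function $\xi:V(\Lambda)\to[0,\infty)$ whose nonempty sets $\{\xi\ge t\}$, $t>0$, are the members of the chain. The smallest member is the set where $\xi$ is maximal. The empty chain is $\xi=0$.

For $A\subseteq V(\Lambda)$, let $C=C(\Lambda,A)$ be the set of nonempty chains whose smallest member is contained in $A$. Let $N=\operatorname{Sd}\Lambda\setminus C$. An interval partition of $\operatorname{Sd}\Lambda$ is *$A$-adapted* if each interval either lies in $C$, or lies in $N$ and is not a singleton.

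Now let $\Lambda=\Lambda_1*\Lambda_2$, where both factors have vertices. Suppose interval partitions of $\operatorname{Sd}\Lambda_1$ and $\operatorname{Sd}\Lambda_2$ are given. For intervals $I=[R,F]$ and $I'=[R',F']$ of these partitions, let $I\times I'$ be the set of faces $\xi$ of $\operatorname{Sd}\Lambda$ whose two restrictions lie in $I$ and $I'$. These sets partition $\operatorname{Sd}\Lambda$. Restriction preserves inclusion of faces, so in the ordered case their lexicographic order is monotone.

We split $I\times I'$ as in Stanley's theory of $P$-partitions [St]. Write $F$ as the chain
$$\{x_1\}\subset\{x_1,x_2\}\subset\dots\subset\{x_1,\dots,x_a\},$$
and number its members $1,\dots,a$. Describe $F'$ likewise by $y_1,\dots,y_b$. Add a symbol $\bot=x_{a+1}=y_{b+1}$ with $\xi(\bot)=0$. Then $I\times I'$ consists of the $\xi$ supported on these vertices that decrease weakly along both sequences, and strictly at the positions in $R$ and $R'$.

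A *labelling* is an injective real function $\lambda$ on these $a+b+1$ symbols such that
$$\lambda(x_i)<\lambda(x_{i+1})\iff i\in R,\qquad \lambda(y_j)<\lambda(y_{j+1})\iff j\in R'.$$
Each shuffle $z=z_1\dots z_{a+b}$ of $x_1\dots x_a$ and $y_1\dots y_b$ defines a facet $F_z$ of $\operatorname{Sd}\Lambda$, the chain of its initial segments. Put $z_{a+b+1}=\bot$ and
$$R_z=\{j:\lambda(z_j)<\lambda(z_{j+1})\},\qquad J_z=[R_z,F_z].$$

**Lemma 3.1.** The intervals $J_z$, suitably ordered, form a monotone partition of $I\times I'$.

*Proof.* Given $\xi\in I\times I'$, sort the symbols by decreasing $\xi$, breaking ties by decreasing $\lambda$. If $\xi(x_i)=\xi(x_{i+1})$ then $i\notin R$, so $x_i$ always precedes $x_{i+1}$. The same holds for the $y_j$. The result is therefore a shuffle $z$ followed by $\bot$, and $\xi\in J_z$.

Conversely, if $\xi\in J_z$, then $\lambda$ decreases along each segment of $z\bot$ on which $\xi$ is constant. So $\xi$ lies in $I\times I'$ and sorts to $z$.

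Order the shuffles by decreasing lexicographic order of their label sequences. Each face is then assigned to the first $F_z$ containing it, which gives monotonicity. ∎

Let $m_i$ be the maximum of $\xi$ on $V(\Lambda_i)$. On $I\times I'$ we have $m_1=\xi(x_1)$ and $m_2=\xi(y_1)$. The increments of a labelling along the two sequences have prescribed signs but arbitrary sizes. This gives three facts.

- **(a)** If $R\ne F$ or $R'\ne\emptyset$, we can choose $\lambda(x_1)>\lambda(y_1)$. Then the $J_z$ with $z_1=x_1$ are not singletons, and they cover exactly the part $m_1\ge m_2$ of $I\times I'$.
- **(b)** If $R\ne\emptyset$, we can choose $\lambda(y_1)>\lambda(x_1)$. Then the $J_z$ with $z_1=y_1$ are not singletons, and they cover exactly the part $m_2\ge m_1$.
- **(c)** If $R\neq F$, no $J_z$ is a singleton, for any labelling.

**Lemma 3.2.** Suppose that $\operatorname{Sd}\Lambda_1$ has an $A_1$-adapted partition and that $\operatorname{Sd}\Lambda_2$ has an interval partition. Then $\operatorname{Sd}(\Lambda_1*\Lambda_2)$ has an $A$-adapted partition for $A=A_1\cup V(\Lambda_2)$, and also one for $A=A_1$.

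*Proof.* This is trivial if $\Lambda_2=\{\emptyset\}$. Otherwise, write $C_1,N_1$ for the sets associated with $(\Lambda_1,A_1)$.

Let $A=A_1\cup V(\Lambda_2)$. A face lies in $N$ exactly when its first restriction lies in $N_1$ and $m_1\ge m_2$. If $I\subseteq C_1$, then $I\times I'\subseteq C$ and any labelling works. If $I\subseteq N_1$, then $R\ne F$ and we use (a).

Let $A=A_1$. A face lies in $C$ exactly when its first restriction lies in $C_1$ and $m_1>m_2$. If $I\subseteq N_1$, then $I\times I'\subseteq N$ and we use (c). If $I\subseteq C_1$, then $R\neq\emptyset$ and we use (b). ∎

## 4. Proofs of Theorems 2 and 1

Part 1 of Theorem 2 is the plain case and part 2 is the ordered case. Like [W3], we start from the handle decomposition of the second barycentric subdivision [RS].

Call the nonempty faces of $\operatorname{Sd}K$ *flags*. The *owner* of a flag $\sigma_0\subsetneq\sigma_1\subsetneq\cdots$ is $\sigma_1$ if $(\sigma_0,\sigma_1)\in W$, and is $\sigma_0$ otherwise. A nonempty face of $\operatorname{Sd}^2K$ is a chain of flags. Let $H_\sigma$ be the set of these chains whose smallest flag is owned by $\sigma$. The sets $H_\sigma$ partition the nonempty faces of $\operatorname{Sd}^2K$.

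In the ordered case, take a linear extension in which matched faces are consecutive, and interchange the two faces of each pair. Any chosen critical vertex can be placed first. The owner of a flag is its earliest member in this order. Enlarging a chain of flags can only shrink its smallest flag, so the partition $(H_\sigma)$ is monotone.

Theorem 2 therefore follows from the next statement.

**Proposition 4.1.** Each $H_\sigma$ has a partition into Morse tiles, monotone in the ordered case, with the following properties.

- If $\sigma$ is matched, all tiles are proper intervals.
- If $\sigma$ is critical of dimension $k$, there is exactly one critical tile, and it has index $k$. The total defect is $\binom n{k+1}$. The number of non-basic tiles is $0$ if $k=0$, and $\binom{n-1}k$ otherwise.

*Proof.* We use induction on $n$. For $n=0$, each $H_\sigma$ is a point. Let $n\geq1$ and $k=\dim\sigma$.

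**Step 1: reduction to the link.** The link of the vertex $\sigma$ in $\operatorname{Sd}K$ is
$$\Lambda=\Lambda^-*\Lambda^+,\qquad \Lambda^-=\operatorname{Sd}\partial\sigma,\qquad\Lambda^+\cong\operatorname{Sd}(\operatorname{lk}\sigma).$$
The vertices of $\Lambda^+$ are the faces strictly containing $\sigma$. For $\psi\in\Lambda$, the flag $\psi\cup\{\sigma\}$ is owned by $\sigma$ exactly when $\psi\subseteq A$, where
$$A=\begin{cases}V(\Lambda^+)\setminus\{\tau\}&\text{if }(\sigma,\tau)\in W,\\ V(\Lambda^+)\cup\{\rho\}&\text{if }(\rho,\sigma)\in W,\\ V(\Lambda^+)&\text{if $\sigma$ is critical.}\end{cases}$$
Let $o$ be the vertex of $\operatorname{Sd}^2K$ given by the flag $\{\sigma\}$. Its star is $o*\operatorname{Sd}\Lambda$. The set $H_\sigma$ consists of all faces containing $o$, together with $C=C(\Lambda,A)$.

An interval partition of $\operatorname{Sd}\Lambda$ thus gives a partition of $H_\sigma$ into the sets
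$$T_J=\{X\cup\{o\}:X\in J\}\cup(J\cap C),$$
one for each interval $J$. Monotonicity is preserved.

Let $J=[R,F]$. If $J\subseteq C$, then $T_J=[R,F\cup\{o\}]$ is a proper interval. If $J\subseteq N$, then $T_J=[R\cup\{o\},F\cup\{o\}]$, which is proper unless $J$ is a singleton.

**Step 2: the two factors.** Let $P$ be $\operatorname{lk}\sigma$ (if $k<n$) or $\partial\sigma$ (if $k>0$). It satisfies the same link hypothesis as $K$ and has smaller dimension. Give it a field as in Lemma 2.2, with a chosen critical vertex $w$.

By induction, $\operatorname{Sd}^2P$ has a tiling by basic tiles that refines its own partition $(H^P_\eta)_\eta$. Add $\emptyset$ to the closed simplex in $H^P_w$. In the ordered case we place $w$ first, and this tile is then the first one. We obtain an interval partition of $\operatorname{Sd}^2P$ with one singleton in $H^P_\eta$ for each critical face $\eta\ne w$, and no other singletons.

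- For $P=\operatorname{lk}\sigma$, let $\tau=\sigma\cup\{w\}$. The flags of $P$ owned by $w$ are those containing $\{w\}$. So $H^P_w\cup\{\emptyset\}$ is the set $N$ of the pair $(\Lambda^+,V(\Lambda^+)\setminus\{\tau\})$. Our partition of $\operatorname{Sd}\Lambda^+$ is therefore $(V(\Lambda^+)\setminus\{\tau\})$-adapted.
- For $P=\partial\sigma$, let $\rho=\sigma\setminus\{w\}$. Use the gradient field matching $X$ with $X\cup\{w\}$ for $\emptyset\ne X\subsetneq\rho$. Its critical faces are $w$ and $\rho$, and $H^P_\rho=C(\Lambda^-,\{\rho\})$. Our partition of $\operatorname{Sd}\Lambda^-$ is therefore $\{\rho\}$-adapted and has exactly one singleton.

**Step 3: matched faces.** Suppose that $\sigma$ is matched. In Step 2, choose $w$ so that $\tau$ or $\rho$ is the partner of $\sigma$. Apply Lemma 3.2 with $\Lambda_1$ the factor containing this partner. We get an $A$-adapted partition of $\operatorname{Sd}\Lambda$. By Step 1, every $T_J$ is a proper interval.

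**Step 4: critical faces.** If $k=0$, then $\Lambda=\Lambda^+$ and $C$ contains all nonempty chains. The interval containing $\emptyset$ gives a closed simplex, of defect $n$. All other $T_J$ are proper intervals.

If $k=n$, then $\Lambda=\Lambda^-$ and $C=\emptyset$. We get one singleton, and otherwise proper intervals.

Let $0<k<n$, and take $\Lambda_1=\Lambda^-$, $\Lambda_2=\Lambda^+$. Then $a=k$, $b=n-k$, and $N$ is given by $m_1\ge m_2$. Fact (a) applies to all pairs $(I,I')$ but one, and yields only proper intervals $T_J$.

In the exceptional pair, $I$ is the unique singleton and $I'$ is the interval containing $\emptyset$. Its labelling satisfies
$$\lambda(x_1)<\dots<\lambda(x_k)<\lambda(\bot)<\lambda(y_{n-k})<\dots<\lambda(y_1).$$
Hence $R_z$ is the set of positions of the $x$'s in $z$. It runs through all $k$-subsets of $\{1,\dots,n\}$.

Put $p=\min R_z$. A face of $J_z$ lies in $C$ exactly when $\xi(y_1)>\xi(x_1)$, that is, when it contains one of the vertices $1,\dots,p-1$ of $F_z$. Therefore
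$$T_{J_z}=T\bigl(F_z\cup\{o\};\ R_z,\ \{o,1,\dots,p-1\}\bigr).$$
This Morse tile is critical only when $R_z=\{n-k+1,\dots,n\}$, and its index is then $k$. It is non-basic exactly when $p>1$, which happens for $\binom{n-1}k$ shuffles. Its defect $p-1$ counts the ways to add a new minimum to $R_z$, so the defects sum to $\binom n{k+1}$. ∎

**Proof of Theorem 1(1).** For all large $d$, the complex $\operatorname{Sd}^dK$ has a gradient field with $c_k$ critical $k$-faces. This goes back to Gallais and Benedetti (see [B]). In this form it follows from [W3, Corollary 1.2] and [SW, Theorem 1.2].

By Adiprasito and Benedetti [AB], every PL ball becomes shellable after sufficiently many barycentric subdivisions. So for large $d$, the complex $\operatorname{Sd}^d(\operatorname{st}v)$ is shellable for every vertex $v$ of $K$.

The relative interior of a nonempty face of $\operatorname{Sd}^dK$ lies in the open star of some such $v$. Its link is then a link in $\operatorname{Sd}^d(\operatorname{st}v)$, hence shellable. Now apply Theorem 2(2) to $\operatorname{Sd}^dK$. ∎

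**Proof of Theorem 1(2).** We may assume that $\mathbb F$ is infinite. Let $L$ be a triangulation of $M$ with $r$ facets, and let $\Theta$ be a linear system of parameters of its face ring $\mathbb F[L]$. Schenzel's formula [Sch], summed over all degrees, states that
$$\dim \mathbb F[L]/(\Theta)=r+\sum_{k=0}^{n-1}\binom n{k+1}\tilde b_k(M;\mathbb F).$$

Take a Morse shelling of total defect $\delta$, with tiles $T(F_i;R_i,Q_i)$ and filtration $L_1\subset\dots\subset L_r=L$. For $i\geq 2$, the kernel of $\mathbb F[L_i]\to\mathbb F[L_{i-1}]$ is a module over the polynomial ring $\mathbb F[F_i]$, generated by $|Q_i|$ monomials. The image of $\Theta$ generates the maximal homogeneous ideal of $\mathbb F[F_i]$. Since $|Q_1|=n+1$, right exactness gives
$$\dim\mathbb F[L]/(\Theta)\le1+\sum_{i\ge2}|Q_i|=r+\delta-n.$$
The claim follows because $b_0=\tilde b_0+1$. ∎

## 5. Proof of Theorem 3

For earlier results on vector fields without critical faces, see Meigniez [M]. We need arbitrary critical numbers.

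**Proposition 5.1.** Let $M$ be as in Theorem 3, and suppose $\sum(-1)^kc_k=\chi(M)$. Then some triangulation of $M$ has a vector field with exactly $c_k$ critical $k$-faces for each $k$.

*Proof.* If $n=1$, match each vertex of a long cycle with the next edge, and then undo $c_0$ pairs.

Let $n\ge2$. Choose a triangulation and a spanning tree of its dual graph. Glue copies of the facets along only the $(n-1)$-faces crossed by the tree. This gives a ball whose boundary $\Gamma$ is a connected simplicial sphere.

Let $Z$ be the subcomplex of the triangulation obtained by deleting all facets and all crossed faces. Then $M$ is obtained by attaching the ball to $Z$ along a simplicial surjection $\Gamma\to Z$ that is injective on each face. Each $(n-1)$-face of $Z$ has two preimages. By starting with a fine triangulation, we may assume that $Z$ has at least $\max_i c_i$ faces of each dimension less than $n$.

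For any $m\geq1$, inserting a collar gives a regular CW decomposition of $M$. Its cells are:

- the faces of $Z$;
- the cells $\alpha\times(j-1,j)$ and $\alpha\times\{j\}$, for nonempty $\alpha\in\Gamma$ and $1\le j\le m$;
- a central $n$-cell bounded by $\Gamma\times\{m\}$.

We match cells layer by layer, adding layers as needed.

*The first layer.* For each $k<n$, reserve $c_k$ faces of $Z$ of dimension $k$. For every other nonempty face of $Z$, choose a preimage $\alpha$ and match the face with $\alpha\times(0,1)$. Reserve $\alpha\times(0,1)$ for $c_n$ facets $\alpha$ of $\Gamma$ that were not chosen. Match each remaining $\alpha\times(0,1)$ with $\alpha\times\{1\}$. The reserved cells will be the critical ones.

*Further layers.* After layer $j$, call $\alpha$ a *token* if $\alpha\times\{j\}$ is unmatched. Counting the Euler characteristic gives
$$\sum_{\text{tokens }\alpha}(-1)^{\dim\alpha}=(-1)^{n-1}.\tag{1}$$
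We can copy the set of tokens to the next layer. For tokens $\alpha$, match $\alpha\times\{j\}$ with $\alpha\times(j,j+1)$. For the other $\alpha$, match $\alpha\times(j,j+1)$ with $\alpha\times\{j+1\}$.

View the tokens as vertices of the Hasse diagram of nonempty faces of $\Gamma$, a connected bipartite graph. Two moves are available.

- Two adjacent tokens can be removed by matching their cells.
- Let $\alpha,\beta,\gamma$ be a path on which only $\alpha$ is a token. Copy the tokens to a new layer, and undo the pairs for $\beta$ and $\gamma$. Match $\alpha\times\{j+1\}$ with $\beta\times\{j+1\}$, and $\beta\times(j,j+1)$ with $\gamma\times(j,j+1)$. This moves the token from $\alpha$ to $\gamma$.

As long as there are tokens of both parities, take a closest pair of opposite parity. A shortest path between them contains no other token, so the moves remove this pair. By (1), we end with a single token, of the parity of $n-1$. Move it to a facet of $\Gamma$ and match it with the central cell. Only the reserved cells are now unmatched.

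*Passing to a triangulation.* Take the barycentric subdivision of this regular CW complex. For a matched pair $\alpha<\beta$, the simplices with interiors in these two open cells form a basis of the chain complex of $(\bar\beta,\partial\beta\setminus\alpha)$, which is acyclic. For a reserved $k$-cell $\beta$, the simplices with interiors in $\beta$ form a basis of the chain complex of $(\bar\beta,\partial\beta)$. Its homology is one-dimensional and lies in degree $k$. Apply Lemma 2.1 to each of these complexes. ∎

**Proof of Theorem 3.** (1) A critical tile of index $k$ contributes $(-1)^k$ to the Euler characteristic, and other tiles contribute $0$ [SW, Lemma 2.5]. This gives necessity. Links in a closed triangulated manifold are Cohen–Macaulay, so Proposition 5.1 and Theorem 2(1) give sufficiency.

(2) An h-tiling has $\chi=c_0+(-1)^nc_n$, and a partition has in addition $c_0=1$. This gives necessity for even $n$. For odd $n$ we have $\chi=0$, so both conditions hold automatically. Conversely, a tiling of type $(c_0,0,\dots,0,c_n)$ is an h-tiling. Apply (1) with $(c_0,c_n)=(\chi,0)$ to get an h-tiling. To get a partition, take $(1,1)$ for odd $n$ and $(1,\chi-1)$ for even $n$.

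(3) The claim is trivial in dimension $0$. Otherwise apply Theorem 2(1) to the field of Lemma 2.2. The result is an h-tiling with exactly one closed simplex. ∎

## 6. Proof of Theorem 4

In a partition of a 3-manifold with few vertices, almost all intervals have $|R|=2$. We build a ball that cannot be covered by such intervals, and then place many copies of it on few vertices.

The obstruction is modelled on the Gauss–Bonnet argument that excludes normal spheres from taut triangulations [L]. The use of a high-genus surface times a long interval follows [EKZ, PZ].

### 6.1. A ball with 17 vertices

**Lemma 6.1.** There is a simplicial 3-sphere $\Sigma$ with 17 vertices, containing a subcomplex $G$, such that:

1. $G$ is a 3-ball with 18 tetrahedra, and $\partial G$ has a cycle through all 17 vertices;
2. each face $X$ of $\Sigma$ has a partition into *blocks*, such that a nonempty subset of $X$ belongs to $G$ exactly when it lies in one block.

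*Proof.* Start from the boundary $\Sigma_0$ of the cyclic 4-polytope on $\mathbb Z/7$. Its facets are the 4-element sets $\{i,i+1,j,j+1\}$. Let $P$ be the path $u_0,\dots,u_6$ with $u_j=2j$. Every triangle of $\Sigma_0$ contains two consecutive residues, so no triangle contains two edges of $P$. Hence $(\Sigma_0,P)$ has property 2.

We use the following operation. Let $u$ be a vertex of a simplicial 3-sphere. Let $\gamma_1,\gamma_2,\gamma_3$ be internally disjoint paths in its link, from a vertex $p$ to a vertex $q$. They cut the link into three discs; let $L_i$ be the one bounded by the two paths other than $\gamma_i$. *Splitting $u$* replaces its star by the union of
$$s_i*L_i,\qquad s_js_k*\gamma_i\quad(\{i,j,k\}=\{1,2,3\}),\qquad s_1s_2s_3p,\qquad s_1s_2s_3q,$$
where $s_1,s_2,s_3$ are new vertices.

The result is again a simplicial 3-sphere. Indeed, rename $u$ as $s_1$. Replace the ball $s_1*(L_2\cup L_3)$ by the cone from $s_2$ over its boundary. Then replace the ball $s_2*(L_3\cup s_1*\gamma_2)$ by the cone from $s_3$ over its boundary. This yields the complex above. Sending each $s_i$ back to $u$ is a simplicial map.

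We split $u_1,\dots,u_5$ in turn into triangles $Z_1,\dots,Z_5$. The required paths exist by Menger's theorem, since graphs of simplicial 2-spheres are 3-connected.

For $u_1$, take $p=u_0$ and $q=u_2$.

For $j\ge2$, the current link of $u_j$ contains the triangle $Z_{j-1}=t_1t_2t_3$ and the vertex $q=u_{j+1}$. Choose paths $\gamma_i$ from $q$ to $t_i$ that meet only at $q$. Extend $\gamma_2$ and $\gamma_3$ by the edges $t_2t_1$ and $t_3t_1$, and split with $p=t_1$. The triangle $t_1t_2t_3$ lies in $L_1$. So the subcomplex induced on $Z_{j-1}\cup Z_j$ has facets
$$t_1t_2t_3s_1,\qquad t_1t_2s_1s_3,\qquad t_1t_3s_1s_2,\qquad t_1s_1s_2s_3.$$
This is a solid octahedron with opposite triangles $Z_{j-1}$ and $Z_j$. Its other boundary edges are the $t_is_{i'}$ with $i\ne i'$.

Let $\Sigma$ be the final sphere, and let $G$ be the preimage of $P$ under the simplicial map $\Sigma\to\Sigma_0$. Property 2 passes to preimages. The complex $G$ consists of a tetrahedron, four octahedra and a tetrahedron, glued in a row along $Z_1,\dots,Z_5$. So it is a ball with 18 tetrahedra. Write $j_i$ for the $i$-th vertex of $Z_j$. Then $\partial G$ contains the cycle
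$$u_0,\,1_1,\,2_2,\,3_1,\,4_2,\,5_1,\,u_6,\,5_3,\,5_2,\,4_3,\,4_1,\,3_3,\,3_2,\,2_3,\,2_1,\,1_3,\,1_2,\,u_0 .\qquad∎$$

Let $B$ be the closure of $\Sigma\setminus G$. It is a PL 3-ball with $\partial B=\partial G$ [RS, Chapter 3]. Since $f_3(\Sigma)=f_1(\Sigma)-f_0(\Sigma)\le\binom{17}2-17=119$, the ball $B$ has at most 101 tetrahedra. The cycle above cuts $\partial B$ into two triangulated 17-gons $D^+$ and $D^-$, each with 15 triangles.

**Lemma 6.2.** Let $B$ be a subcomplex of a closed triangulated 3-manifold with a Morse tiling. Then the tile of some tetrahedron of $B$ is not an interval $[R,F]$ with $|R|=2$.

*Proof.* For a nonempty face $X$ of $\Sigma$, let $b(X)$ be its number of blocks, and put
$$\omega(X)=(-1)^{|X|}\,(b(X)-1).$$
This vanishes on $G$, so it is supported on the interior faces of $B$.

We have $b(X)=\sum(-1)^{|Y|-1}$, summed over the nonempty $Y\in G$ with $Y\subseteq X$. Links in $\Sigma$ are spheres, so $\sum_{X\supseteq Y}(-1)^{|X|}=1$ for each face $Y$. Therefore
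$$\sum_{X\ne\emptyset}\omega(X)=\chi(G)+\chi(\Sigma)=1.$$

Now let $F$ be a tetrahedron of $B$, and let $R\subset F$ have two elements. The sum of $(-1)^{|X|}$ over $R\subseteq X\subseteq S$ is $1$ if $S=R$, and $0$ otherwise. Summing over the blocks $A$ of $F$, we get
$$\sum_{X\in[R,F]}\omega(X)=\sum_A\ \sum_{\substack{X\in[R,F]\\X\cap A\neq\emptyset}}(-1)^{|X|}=-\#\{A:F\setminus A=R\}\le0 .$$

Interior faces of $B$ lie only in tetrahedra of $B$. So the tiles of these tetrahedra have total weight $1$, and they cannot all have the stated form. ∎

**Lemma 6.3.** Suppose a closed triangulated 3-manifold with $f_0$ vertices contains $\beta$ copies of $B$, no two sharing a tetrahedron. Then every Morse tiling of it has at least $\beta/2-f_0$ non-basic tiles.

*Proof.* For a tile $T$, put
$$\phi(T)=2+2\,\#\{\text{vertices in }T\}-\#\{\text{triangles in }T\}.$$
Since $f_2=2f_3$, we have $\sum_T\phi(T)=2f_0$.

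A closed simplex has $\phi=6$. Intervals with $|R|=1,2,3,4$ have $\phi=1,0,1,2$ respectively. Every Morse tile has $\phi\ge-1$, because a tile containing four triangles has $R=\emptyset$ and so contains a vertex.

Let $u$ be the number of non-basic tiles. Let $e$ be the number of basic tiles other than intervals with $|R|=2$. Then $e-u\le2f_0$. Lemma 6.2 gives $\beta\le e+u\le2f_0+2u$. ∎

### 6.2. Many copies on few vertices

**Proof of Theorem 4(1).** Consider the regular tessellation of the hyperbolic plane by 17-gons, with 1700 around each vertex. Its symmetry group is a finitely generated linear group, hence residually finite and virtually torsion-free. So it has closed orientable quotient surfaces of arbitrarily large injectivity radius.

Fix such a surface $S$ in which the polygons are embedded, and any two meet in a vertex, in an edge, or not at all. If $S$ has $v$ vertices, it has $100v$ polygons.

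Attach one copy of $B$ for each polygon to the 1-skeleton of $S$, identifying the 17-cycle with the boundary of the polygon. By the intersection property, the result $Y$ is a simplicial complex. It has only $v$ vertices. The copies of $D^+$ form a triangulation $S^+$ of $S$, and the copies of $D^-$ form another one, $S^-$.

Let $\Pi^\pm$ be a standard staircase triangulation of $S^\pm\times[0,1]$. It has three tetrahedra over each triangle. All its vertices lie on its two ends, and each end is an induced subcomplex.

Embed $S$ as a PL surface in a ball of the given 3-manifold $M$. It cuts $M$ into two pieces $M_1$ and $M_2$. A PL triangulation of the boundary of a compact PL manifold extends to the manifold [A]. So we can triangulate both pieces with boundary $S^-$. After stellar subdivision of all interior faces, in order of decreasing dimension, these boundaries are induced subcomplexes.

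Now glue the following pieces in a row, with $2m$ copies of $Y$:
$$M_1,\ \ Y,\Pi^+,Y,\Pi^-,\ \ \dots,\ \ Y,\Pi^+,Y,\Pi^-,\ \ M_2 .$$
Each $Y$ is glued to one neighbour along $S^+$ and to the other along $S^-$. The gluing surfaces are induced in these neighbours, so the result $K_m$ is a simplicial complex.

Topologically, $K_m$ arises from $M$ by taking $2m$ parallel copies of $S$ and thickening the interior of each polygon into a lens-shaped ball. Hence $K_m$ triangulates $M$.

As $m\to\infty$,
$$\beta=200mv,\qquad f_0=2mv+O(1),\qquad f_3\le200mv\,(101+45)+O(1)=29200mv+O(1).$$
By Lemma 6.3, any Morse tiling of $K_m$ has at least $98mv-O(1)$ non-basic tiles. Since $98\cdot300>29200$, this exceeds $f_3/300$ for large $m$.

For $M=S^3$ we obtain a non-partitionable sphere. Deleting one facet $F$ gives a non-partitionable ball, since a partition of that ball would extend to the sphere by adding $[F,F]$. ∎

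### 6.3. Joins

**Proof of Theorem 4(2).** Let $E$ be a nonempty face of a Morse tiled complex, other than a facet. For a tile $T=T(F;R,Q)$ with $F\supseteq E$, we have
$$\{X\subseteq F\setminus E:\ X\cup E\in T\}=\begin{cases}[R\setminus E,\ F\setminus E]&\text{if }Q\cap E\ne\emptyset,\\ T(F\setminus E;\ R\setminus E,\ Q)&\text{if }Q\cap E=\emptyset.\end{cases}$$
After deleting $\emptyset$, these sets form a Morse tiling of $\operatorname{lk}E$. Its non-basic tiles all come from tiles with $Q\cap E=\emptyset$.

Let $K$ be a 3-sphere from part 1, with $r$ facets. Let $J$ be the join of 300 copies of $K$. It is a PL sphere of dimension 1199 with $r^{300}$ facets. Suppose that $J$ has a Morse tiling.

Fix a factor. Each of the $r^{299}$ facets $E$ of the join of the other factors has link $K$. By part 1, more than $r/300$ of the tiles with $F\supseteq E$ have their set $Q$ inside the fixed factor. So in total more than $r^{300}/300$ tiles have $Q$ inside this factor.

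Since $Q\neq\emptyset$, no tile is counted for two factors. Summing over the factors gives more than $r^{300}$ tiles, a contradiction.

Finally, let $n\ge1200$. The $(n-1199)$-fold suspension of $J$ is a PL $n$-sphere in which $J$ is the link of a nonempty face $E$. Take its connected sum with any PL triangulation of the given manifold, along a facet not containing $E$. The result is a PL triangulation of that manifold, and the link of $E$ is still $J$. So it has no Morse tiling. ∎

**What remains open.** The constants in Theorem 4 are not optimized, and I do not know whether every triangulated closed 3-manifold is Morse tileable. Theorem 3(3) does not decide whether one barycentric subdivision suffices, which is a case of Garsia's conjecture (see [JV, Remark 3.11]).
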